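\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\CC}{\mathbb C}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Hirota equations with three-soliton solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the bilinear partial differential equations $P(D)\tau\cdot\tau=0$,
of any order and in any number of variables, that satisfy Hirota's three-soliton
condition. Unless $P$ is a quadratic form or a product of linear factors, the
equation is a reduction of the KP, Hirota--Satsuma--Ito, BKP or Hietarinta
equation. We deduce that the three-soliton condition implies the $N$-soliton
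condition for all $N$. The only exceptions are products of four linear forms,
and they are determined exactly.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

In terms of the tau-function, the Kadomtsev--Petviashvili (KP) equation reads
\[
(D_1^4+3D_2^2-4D_1D_3)\,\tau\cdot\tau=0,
\]
where
$P(D)\tau\cdot\tau=P(\partial_{\bf s})\,\tau({\bf t}+{\bf s})\tau({\bf t}-{\bf s})|_{{\bf s}=0}$.
It is the first of an infinite hierarchy of compatible bilinear equations
\cite{JM}. Natanzon and Zabrodin \cite{NZ} constructed all formal solutions of
this hierarchy from freely prescribed Cauchy-like data. Results of this kind take
the hierarchy as given, and one would like to know how exceptional it is. Which
equations
\begin{equation}\label{hirota}
P(D_1,\dots,D_n)\,\tau\cdot\tau=0,\qquad P(-k)=P(k),\quad P(0)=0,
\end{equation}
with a polynomial $P$ are integrable?

The standard criterion is due to Hirota \cite{H80}: it should be possible to
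combine any number $N$ of solitons into an exact solution. For $N=2$ this puts no
restriction on $P$. For each $N\ge3$ it is an algebraic identity, the
{\it $N$-soliton condition}. It is a long-standing conjecture that the
three-soliton condition implies all the others (see \cite[\S3.2]{Zh} and
\cite{S2}), and this condition is routinely used as a test of integrability.

In 1987 Hietarinta \cite{Hi87,Hi97} carried out a computer search among
polynomials of degree at most eight. Besides degenerate examples, he found only
the following four and their reductions:
\begin{align}
&x^4+3y^2-4xz &&\text{(KP)},\label{KP}\\
&x^3y-yz+\alpha x^2 &&\text{(Hirota--Satsuma--Ito)},\label{HSI}\\
&x^6-5x^3y-5y^2+9xz &&\text{(BKP)},\label{BKP}\\
&x^4-xy^3+\alpha x^2+\beta xy+\gamma y^2 &&\text{(Hietarinta)}.\label{Hiet}
\end{align}
Here $x,y,z$ stand for the Hirota derivatives, and $\alpha,\beta,\gamma$ are
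arbitrary constants.

We prove that this list is complete in all degrees and for any number of
variables, and we find all the degenerate examples as well
(Theorem~\ref{classification}). We then settle the conjecture
(Theorem~\ref{main}). It is true for every partial differential equation
(\ref{hirota}), except when $P$ is a product of four distinct linear forms. In
particular, KP, BKP and the Hirota--Satsuma--Ito equation are the only
non-degenerate equations (\ref{hirota}) in three variables that are integrable in
Hirota's sense, and there are none in four or more variables. The main step is to
bound the degree of $P$. For this we send two wave vectors to infinity along a
branch of the dispersion curve, keeping their difference finite.

Earlier results in unbounded degree concern special classes of polynomials.
G\"urses and Pekcan \cite{GP} studied monomials and the polynomials
$x(x^3+y)^{2m+1}$. Shi \cite{S1} considered a variant of the conjecture in which
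all solitons belong to one component of the dispersion variety. He proved it, with
classifications, for several classes that include graph-type dispersion laws,
quadrics and the KP surface. Further partial results are given in \cite{S2}, where
cones, Newton polygons, colliding and small wave vectors, and equation
(\ref{Hiet}) also appear. Special cases of the auxiliary statements below may
therefore overlap with these works, on which the proofs do not rely. We follow
Hietarinta's original formulation, in which all solitons of the equation are
admitted.

\subsection{Preliminaries}

Throughout, $P$ is a non-zero even polynomial on $\CC^n$ with $P(0)=0$. We denote
its degree by $d$ and its homogeneous components by $P_j$. The set
$V=\{k\in\CC^n:P(k)=0\}$ is the {\it dispersion variety}.

\paragraph{Soliton conditions.}
Put $A(a,b)=-P(a-b)/P(a+b)$. The $N$-soliton tau-function with wave vectors
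$k_1,\dots,k_N\in V$, where $P(k_i+k_j)\ne0$ for $i\neq j$, is
\begin{equation}\label{tau}
\tau=\sum_{J\subset\{1,\dots,N\}}\ \prod_{i,j\in J,\ i<j}A(k_i,k_j)
\prod_{i\in J}\ep_i\,e^{(k_i,{\bf t})}.
\end{equation}
Define
\begin{equation}\label{SN}
S_N(k_1,\dots,k_N)=\sum_{\sigma\in\{\pm1\}^N}P\Bigl(\sum_i\sigma_ik_i\Bigr)
\prod_{i<j}\sigma_i\sigma_j\,P(\sigma_ik_i-\sigma_jk_j).
\end{equation}
Expanding in the $\ep_i$, one sees that (\ref{tau}) solves (\ref{hirota}) for all
$\ep_i$ if and only if the sum (\ref{SN}) vanishes for every subset of the wave
vectors \cite{H80}.

\begin{definition}
The polynomial $P$ satisfies the $N$-soliton condition $(H_N)$ if $S_N=0$ on
$V^N$.
\end{definition}

Conditions $(H_1)$ and $(H_2)$ always hold. The function $S_N$ is symmetric, and
it changes at most by a sign under $k_i\to-k_i$. It vanishes if
$P(k_i+k_j)=P(k_i-k_j)=0$ for some $i\ne j$. This happens, in particular, when two
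of the vectors lie in a linear subspace contained in $V$.

If $P$ is a polynomial in a single linear form, then (\ref{hirota}) is an ordinary
differential equation. Otherwise we say that $P$ {\it defines a PDE}.

\paragraph{Reductions and leading parts.}
A {\it reduction} of $P$ is a polynomial ${\rm const}\cdot P\circ L$, where $L$ is
any linear map. If real weights are assigned to the coordinates, the
{\it leading part} of $P$ is the sum of its monomials of maximal weight. It is a
limit of reductions of $P$.

\begin{lemma}\label{stable}
Condition $(H_N)$ is inherited by reductions and by limits of polynomials of
bounded degree. In particular, it is inherited by leading parts.
\end{lemma}

\begin{proof}
For reductions this is clear from (\ref{SN}). If $P^{(j)}\to P\ne0$, then by the
Hurwitz theorem every zero of $P$ is a limit of zeros of the $P^{(j)}$.
\end{proof}

By a {\it plane} we mean a two-dimensional linear subspace. Restriction to a
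generic plane preserves the degrees of homogeneous polynomials, their coprimality,
and the property of being square-free. Hence divisibility of homogeneous
polynomials can be tested on generic planes, and so can the property of being a
power of a linear form. Applying this to the product of the non-zero $P_j$, we see
that if $P$ defines a PDE, then so does its restriction to a generic plane.

\paragraph{Binary quartics.}
The form $\sum_j\binom4j b_jx^{4-j}y^j$ has the invariant
$I=b_0b_4-4b_1b_3+3b_2^2$, whose vanishing does not depend on the coordinates.
Suppose that $I=0$ and that $y$ divides the form, so that $4b_1b_3=3b_2^2$. If
$b_1\ne0$, a shift $x\to x+\beta y$ makes $b_2=0$, and then $b_3=0$. If $b_1=0$,
then $b_2=0$. Thus a substitution $x\to\alpha x+\beta y$ brings the form to a
multiple of one of
\begin{equation}\label{normal}
y(x^3+y^3),\qquad x^3y,\qquad xy^3,\qquad y^4 .
\end{equation}
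In particular, a form with $I=0$ has no root of multiplicity exactly two. If its
roots are distinct, it is equivalent to $x^4-xy^3$. This is the equianharmonic
case, in which the cross-ratio of the roots satisfies $\lambda^2-\lambda+1=0$.

\section{The three-soliton condition for quasi-homogeneous polynomials}

\subsection{Equivalent forms of the condition}

Condition $(H_3)$ states that for all $a,b,c\in V$
\begin{equation}\label{three}
\begin{split}
\tfrac12S_3={}&P(a+b+c)P(a-b)P(a-c)P(b-c)\\
&+P(a+b-c)P(a-b)P(a+c)P(b+c)\\
&+P(a-b+c)P(a+b)P(a-c)P(b+c)\\
&+P(a-b-c)P(a+b)P(a+c)P(b-c)=0 .
\end{split}
\end{equation}
Where the denominators do not vanish, this is equivalent to
\begin{equation}\label{Tform}
\sum_\pm\frac{P(a+b+c)}{P(a+b)P(a+c)P(b+c)}=0 .
\end{equation}
Here and below $\sum_\pm$ is the sum over the four ways of changing the signs of
three arguments, up to a common sign. Next, put
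\[
\Delta_c(a,b)=A(a,c)A(b,c)-A(a+b,c).
\]
Dividing (\ref{three}) by $P(a+b)P(a+c)P(b+c)$, we get
\begin{equation}\label{B}
A(a,c)P(c+a-b)+A(b,c)P(c-a+b)=\frac{P(a-b)}{P(a+b)}\,P(c+a+b)\,\Delta_c(a,b),
\end{equation}
which can also be written as
\begin{equation}\label{B2}
P(a-b)P(c+a+b)\,\Delta_c(a,b)=A(b,c)\,P(a+b)P(c+a-b)\,\Delta_c(a,-b).
\end{equation}
Finally, if $P(a+c)P(b+c)P(a+b+c)\neq0$, then (\ref{three}) gives
\begin{equation}\label{fusion}
A(a,c)A(b,c)=A(a+b,c)\qquad\text{when }P(a+b)=0,\ \ P(a-b)\ne0 .
\end{equation}

\begin{remark}
Relation (\ref{fusion}) is the familiar rule for resonant solitons, cf.\
\cite{HI}. It makes $\log A(\cdot,c)$ additive on resonant triples, as in the
theory of degenerate dispersion laws \cite{ZS}.
\end{remark}

\subsection{Products of linear factors}

We will use the function
\[
\phi(u,v,w)=\frac{u+v+w}{(u+v)(u+w)(v+w)} .
\]
Its product with $(u^2-v^2)(u^2-w^2)(v^2-w^2)$ is
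\begin{equation}\label{alternant}
(u+v+w)(u-v)(u-w)(v-w)=
\det\begin{pmatrix}u^3&u&1\\v^3&v&1\\w^3&w&1\end{pmatrix}.
\end{equation}
No monomial of this determinant is even in all variables, so $\sum_\pm\phi=0$.
At the points $(1,2,3)$, $(-1,2,3)$, $(1,-2,3)$, $(1,2,-3)$ the function $10\phi$
takes the values
\begin{equation}\label{values}
1,\quad 4,\quad -5,\quad 0 .
\end{equation}

\begin{lemma}\label{forms}
Let $P=\ell_1^{m_1}\cdots\ell_r^{m_r}$, where $r\ge3$ and the $\ell_j$ are
pairwise non-proportional linear forms. Then $(H_3)$ holds if and only if either
$r=3$ and exactly two of the $m_j$ are odd, or $r=4$ and all $m_j=1$.
\end{lemma}

\begin{proof}
Let $L_j=\ker\ell_j$. Only triples taken from three different hyperplanes need to
be considered. Since $\phi(0,v,w)=1/(vw)$, for generic $k_i\in L_i$, $i=1,2,3$,
equation (\ref{Tform}) becomes
\[
\sum_\sigma(\sigma_2\sigma_3)^{m_1}(\sigma_1\sigma_3)^{m_2}(\sigma_1\sigma_2)^{m_3}
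\prod_{j\ge4}\phi\bigl(\sigma_1\ell_j(k_1),\sigma_2\ell_j(k_2),
\sigma_3\ell_j(k_3)\bigr)^{m_j}=0 .
\]
As $d$ is even, this settles the case $r=3$. If $r=4$ and all $m_j$ are odd, the
equation reads $\sum_\pm\phi^{m_4}=0$. This is true for $m_4=1$ and, by
(\ref{values}), false for $m_4>1$. It remains to show that for $r\ge4$ condition
$(H_3)$ forces $r=4$ and all $m_j$ odd. We may restrict $P$ to a generic plane, so
that the $L_j$ are lines.

Call two of the lines $L,L'$ {\it adjacent} if $P(a+b)$ and $P(a-b)$ never vanish
together for non-zero $a\in L$, $b\in L'$. Every line $L$ has at least two
neighbours. Indeed, place $L$ at infinity of the projective line, so that the other
lines become points of $\CC$. The directions of $a+b$ and $a-b$ are symmetric about
the point $L'$. Hence each vertex of the convex hull of these points is adjacent
to $L$.

Take $0\ne c\in L_1$ and normalize the forms by $\ell_j(c)=1$, $j\ne1$. For
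$k\notin L_1$,
\[
A(k,Tc)=(-1)^{m_1+1}\prod_{j\ne1}
\Bigl(\frac{T-\ell_j(k)}{T+\ell_j(k)}\Bigr)^{m_j}.
\]
There are adjacent lines $L,L'$ different from $L_1$. Let $a\in L$ and $b\in L'$
be non-zero vectors whose sum lies on one of the $r-3$ lines other than
$L,L',L_1$. Expanding (\ref{fusion}) as $T\to\infty$, we find that $m_1$ is odd
and that
\[
\Phi(a,b,a+b)=0,\qquad\text{where}\quad
\Phi(k,k',k'')=\sum_{j\ne1}m_j\,\ell_j(k)\ell_j(k')\ell_j(k'').
\]
By symmetry, all $m_j$ are odd.

Suppose that $r\ge5$. Then $\Phi(L,L',\cdot)=0$ for every adjacent pair not
containing $L_1$. Choose as $L_1$ a line with the least number of neighbours. At
least two other lines then have two neighbours different from $L_1$. This is
clear if the least number is at least three, and otherwise it holds for the $r-3$
lines not adjacent to $L_1$. So $\Phi(L,\cdot,\cdot)=0$ for two different lines
$L$, whence $\Phi=0$. But $\Phi(c,c,c)>0$.
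\end{proof}

\begin{lemma}\label{parallel}
Let $P=\pi(x)y^m$, $m\ge1$, satisfy $(H_3)$, and let $\pi$ have a non-zero root.
Then $\pi={\rm const}\cdot x^l(x^2-u^2)^r$, and $l$ and $m$ are odd.
\end{lemma}

\begin{proof}
Let $u,v$ be roots of $\pi$, with $|u|$ maximal. Take $a=(u,y_1)$, $b=(v,y_2)$,
$c=(t,0)$. After cancelling $(y_1y_2(y_1^2-y_2^2))^m$, we obtain (\ref{three})
with $P,a,b,c$ replaced by $\pi,u,v,t$. For $v=u$ and $t=2u$ it gives
$\pi(0)^2\pi(3u)^2=0$, so $\pi(0)=0$. For $v=u$ and generic $t$ it now gives
$\pi(t)+\pi(-t)=0$. Thus $\pi$ and $m$ are odd, and the identity takes the form
\begin{equation}\label{Gamma}
\pi(u-v)\,\Gamma(u,v)=\pi(u+v)\,\Gamma(u,-v),\qquad
\Gamma(u,v)=\prod_{i=1}^3\pi(t+z_i)-\prod_{i=1}^3\pi(t-z_i),
\end{equation}
where $(z_1,z_2,z_3)=(u+v,-u,-v)$. The power sums of the $z_i$ are $p_1=0$,
$p_2=2(u^2+uv+v^2)$, $p_3=3uv(u+v)$ and $p_5=\frac56p_2p_3$. Put $f=\log\pi(t)$
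and $e=\deg\pi\ge3$. As $t\to\infty$,
\begin{align*}
\Gamma(u,v)&=2\pi^3\exp\Bigl(\frac{p_2f''}{2}+O(t^{-4})\Bigr)
\sinh\Bigl(\frac{p_3f'''}{6}+\frac{p_5f^{(5)}}{120}+O(t^{-7})\Bigr)\\
&=uv(u+v)\,\pi^3f'''\,
\bigl(1-(e-1)(u^2+uv+v^2)\,t^{-2}+O(t^{-4})\bigr).
\end{align*}
If $v\ne0,\pm u$, the polynomials $\Gamma(u,\pm v)$ in $t$ are therefore linearly
independent. Then $u+v$ and $u-v$ are both roots of $\pi$, contrary to the choice
of $u$.
\end{proof}

\subsection{Hyperbolas and parabolas}

\begin{lemma}\label{hyperbola}
Let $P=x^iy^jh(x^py^q)$, where $p,q\ge1$ and $h$ is a non-constant polynomial with
$h(0)\ne0$. If $P$ satisfies $(H_3)$, then $d=4$.
\end{lemma}

\begin{proof}
We may assume that $h$ is monic of degree $r$ and that $i\ge j$. The number
$\mu=i+j$ is even and positive. The monic polynomial $g(x)=P(x,1)$, of degree
$e=i+pr$, has the root $0$ and a non-zero root.

Let $w$ be a root of $h$ of maximal modulus, and put $\eta(T)=(wT^{-p})^{1/q}$.
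In (\ref{B}) take
\[
a=(T+s,\eta(T+s)),\qquad b=(T,\eta(T)),\qquad c=(x,1),
\]
where $g(x)=0$, $s\ne0$ and $T\to+\infty$. The monomial $x^py^q$ tends to $0$ at
$a-b$ and to $2^{p+q}w$ at $a+b$. Therefore
\begin{equation}\label{lambda}
\frac{P(a-b)}{P(a+b)}\sim\lambda\Bigl(\frac s{2T}\Bigr)^{\mu},\qquad
\lambda=\Bigl(-\frac pq\Bigr)^{j}\frac{h(0)}{h(2^{p+q}w)},\qquad
|\lambda|\le\frac{(p/q)^j}{(2^{p+q}-1)^r}.
\end{equation}
Further, $P(c+a+b)\sim(2T)^e$, and $A(a,c)$, $A(b,c)$, $A(a+b,c)$ all tend to
$(-1)^{e+1}$. So
\begin{equation}\label{E}
E_x(s):=g(x+s)+g(x-s)=(-1)^{e+1}\lambda s^\mu
\lim_{T\to\infty}(2T)^{e-\mu}\Delta_c(a,b).
\end{equation}

If $e$ is even, then $\Delta_c(a,b)\to2$. Hence $e=\mu$, $\lambda=-1$ and
$E_x(s)=2s^\mu$.

Let $e$ be odd. For $k=(X,Y)$ the function $A(k,c)$ is holomorphic in $(1/X,Y)$
near $(0,0)$. Its restriction to $1/X=0$ does not depend on $x$, and its derivative
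in $1/X$ at the origin is $-2ex+{\rm const}$. For two different roots $x,x'$ of $g$
we thus have
\[
\Delta_c(a,b)-\Delta_{c'}(a,b)\sim-3e(x-x')/T .
\]
On the other hand, the leading term of $E_x(s)-E_{x'}(s)$ is $2e(x-x')s^{e-1}$.
Comparison with (\ref{E}) gives $e=\mu+1$ and $\lambda=-1/3$. A change of $s$
changes $\Delta_c(a,b)$ by $o(1/T)$, so the limit in (\ref{E}) does not depend
on $s$.

In both cases $e\le\mu+1$, $|\lambda|\ge1/3$, and $E_x(s)$ is a multiple of
$s^\mu$ for every root $x$. Let $x$ be a vertex of the convex hull of the roots of
$g$, and let $m$ be its multiplicity. Then
\[
g(x+s)={\rm const}\cdot s^m\Bigl(1+s\sum_{x'\ne x}\frac1{x-x'}+\cdots\Bigr),
\]
where the other roots $x'$ are counted with multiplicity. The sum is non-zero,
since its terms lie in an open half-plane. So $E_x(s)$ contains $s^m$ or
$s^{m+1}$, and $m\ge\mu-1$. There are at least two vertices, whence
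$2(\mu-1)\le e\le\mu+1$. It follows that $\mu=2$, $j\le1$ and $p\le2$. Now the
bound in (\ref{lambda}) allows $|\lambda|\ge1/3$ only for $p=q=r=1$. Thus
$d=\mu+r(p+q)=4$.
\end{proof}

\begin{lemma}\label{parabola}
Let $\gamma\ge3$ be an integer, and let $P$ satisfy $(H_3)$.
\begin{itemize}
\item[(a)] If $P=x^l(y-x^\gamma)^m$ with $\gamma$ odd, $l\ge0$, $m\ge1$, then
$l=m=1$ and $\gamma\le5$.
\item[(b)] If $P=(y-x^\gamma)(y-\kappa x^\gamma)$ with $\kappa\ne1$, then
$\gamma=3$, and either $\kappa=0$ or $P$ becomes a multiple of $x^6-5x^3y-5y^2$
after a rescaling of $y$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (a), take $a=(1+\ep,(1+\ep)^\gamma)$, $b=(1,1)$,
$c=(\ep s,(\ep s)^\gamma)$ and let $\ep\to0$. Then $A(a,c)$ and $A(b,c)$ tend to
$(-1)^{m+1}$, and $\Delta_c(a,b)\to2$. The terms of order $\ep^{l+m}$ in (\ref{B})
give
\[
(-1)^{m+1}\bigl((1+s)^l+(1-s)^l\bigr)=2 .
\]
So $m$ is odd and $l\le1$, and $l=1$ by parity. We may now take $c=(0,\ep s)$
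instead. This gives $(\gamma+s)^m+(\gamma-s)^m=2\gamma^m$, so $m=1$.

From now on we treat both cases together, with $c=(1,1)$. Write
\[
\log\frac{P(1+t,1)}t=\sum_{j\ge0}\alpha_jt^j,\qquad
\theta_j(u,v)=(u+v)^j-u^j-v^j .
\]
For $k=(x,y)$ with $x\ne0$ put $k_\ep=(\ep x,\ep^\gamma y)$. Then
\[
P(c+k_\ep)=P(1+\ep x,1)\Bigl(1+\ep^{\gamma-1}\,\frac yx\,\chi(\ep x)
+O(\ep^{2\gamma-1})\Bigr)
\]
with $\chi$ holomorphic at $0$. Since $2\gamma-1\ge\gamma+2$, it follows that
\[
\log A(k_\ep,c)=-2\sum_{j\ \rm odd}\alpha_j(\ep x)^j-2\chi'(0)\,\ep^\gamma y
+O(\ep^{\gamma+2}).
\]
The terms linear in $k$ do not contribute to the leading order of $\Delta_c$.
Suppose that $\alpha_3\ne0$ and put $j=3$, or suppose that $\alpha_3=0$,
$\alpha_5\ne0$, $\gamma\ge4$ and put $j=5$. Let $a,b$ be generic points of
components of $V$ other than $x=0$, with first coordinates $u,v$. Then
$\Delta_c(a_\ep,\pm b_\ep)\sim2\alpha_j\ep^j\theta_j(u,\pm v)$, and (\ref{B2})
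yields
\begin{equation}\label{theta}
P(a-b)\,(u+v)\,\theta_j(u,v)=P(a+b)\,(u-v)\,\theta_j(u,-v).
\end{equation}
To compute $\alpha_3$, note that the coefficient of $t^3$ in
$\log\bigl(((1+t)^\gamma-1)/t\bigr)$ equals $-(\gamma-1)(\gamma-3)/24$.

(a) Here $24\alpha_3=(5-\gamma)(1+\gamma)$ and
$P(a\pm b)=-(u\pm v)\theta_\gamma(u,\pm v)$. If $\gamma\ne5$, then (\ref{theta})
says that the function
$\theta_\gamma(1,v)/\theta_3(1,v)=\frac\gamma3\bigl(1+\frac{\gamma-3}2v+\cdots\bigr)$
is even. Hence $\gamma=3$.

(b) Here (\ref{theta}) fails at $a=(1,1)$, $b=(1,\kappa)$, and so at generic
nearby points. Therefore $\alpha_3=0$, and also $\alpha_5=0$ if $\gamma\ge4$. For
$\kappa=0$ this gives $\gamma=3$. Let $\kappa\ne0$ and put
\[
\zeta=\gamma\,\frac{1+\kappa}{1-\kappa},\qquad g=\frac{\gamma^2-\zeta^2}4 .
\]
The first five derivatives of $\log(1-\kappa e^{\gamma L})$ at $L=0$ are
\[
(\gamma-\zeta)/2,\quad g,\quad \zeta g,\quad g(\gamma^2-6g),\quad
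\zeta g(\gamma^2-12g).
\]
Substituting $L=\log(1+t)$, we find
\begin{align*}
24\alpha_3&=-\gamma^2+8\gamma-3-12g+4\zeta(g-1),\\
120\alpha_5&=(\text{terms even in }\zeta)
+\zeta\bigl(-12+35g+g(\gamma^2-12g)\bigr).
\end{align*}
A rescaling of $y$ replaces $\kappa$ by $1/\kappa$ and $\zeta$ by $-\zeta$, so the
parts even and odd in $\zeta$ vanish separately. If $\zeta=0$, then $\alpha_3=0$
means $(2\gamma-1)(2\gamma-3)=0$, which is impossible. Hence $g=1$ and
$(\gamma-3)(\gamma-5)=0$. For $\gamma=5$ the odd part of $120\alpha_5$ is
$36\zeta\ne0$. Thus $\gamma=3$ and $\zeta^2=5$, that is,
$(1+\kappa)^2=-5\kappa$. The substitution $y\to-(1+\kappa)y$ gives the required
form.
\end{proof}

\subsection{Cones}

\begin{proposition}\label{cone}
A homogeneous polynomial satisfying $(H_3)$ is a quadratic form or a product of
linear forms.
\end{proposition}

\begin{proof}
Let $P$ have a non-linear irreducible factor $f$ of multiplicity $m$. By Bertini's
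theorem we may assume that $n=3$. Choose coordinates in which $(1:0:0)$ is a
generic point of the projective curve $f=0$, and this curve is given near the point
by $z=y^2+O(y^3)$, $x=1$. The leading part of $P$ for the weights $(0,-1,-2)$ is
proportional to $x^e(xz-y^2)^m$, where $e=d-2m$ is even. For the vectors
$u_i(1,s_i,s_i^2)$, $i=1,2,3$, condition (\ref{Tform}) for this polynomial becomes
\[
\sum_\pm\phi(u_1,u_2,u_3)^e\Bigl(\sum_{i<j}u_iu_j(s_i-s_j)^2\Bigr)^m=0,
\]
where the signs of the $u_i$ are varied. By continuity this holds for all $s_i$.

If $e>0$, take $u=(1,2,3)$ and $s=(1,0,0)$. By (\ref{values}) we get
$5^m+4^e(-5)^m+5^e=0$. But the left hand side is positive for even $m$ and is not
divisible by $3$ for odd $m$. So $e=0$. Taking all $u_iu_j(s_i-s_j)^2$ equal to
$1$, we get $3^m+3(-1)^m=0$. Hence $m=1$ and $d=2$.
\end{proof}

\section{The three-soliton condition in two variables}

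\subsection{Branches at infinity}

For large $T>0$ we factor $P(x,T)=\rho(T)\prod_j(x-\xi_j(T))$, where the $\xi_j$
are convergent Puiseux series at infinity.

\begin{lemma}\label{branch}
Let $P=\pi(x)y^e+\cdots$, of degree $e\ge1$ in $y$, satisfy $(H_3)$. Suppose that
one of the $\xi_j$ has the form $\xi(T)\sim\kappa T^\beta$ with $\kappa\ne0$ and
$0\le\beta<1$. Then either $P=\pi(x)(y-\omega(x))^e$ with an odd rational function
$\omega$, or $e=2$ and $\pi$ is constant.
\end{lemma}

\begin{proof}
Among the branches with exponent $\beta$, choose $\xi$ with $|\kappa|$ maximal.
Put
\[
a=(\xi(T+s),T+s),\qquad b=(\xi(T),T),\qquad T\to+\infty .
\]
Then $a-b\to(0,s)$. A bounded shift of $T$ changes a branch $\xi_j=o(T)$ by
$o(1)$, and it multiplies any other branch by $1+o(1)$. So for fixed $c=(x,y)$
\[
P(a+c),\ P(b+c)=\Lambda_1(T)\bigl(\varpi_1(x)+o(1)\bigr),\qquad
P(a+b+c)=\Lambda_2(T)\bigl(\varpi_2(x)+o(1)\bigr),
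\]
where $\Lambda_1,\Lambda_2\ne0$ do not depend on $c$ and $s$, and
\[
\varpi_1(x)=\prod_j\bigl(x+\lim(\xi(T)-\xi_j(T))\bigr),\qquad
\varpi_2(x)=\prod_j\bigl(x+\lim(2\xi(T)-\xi_j(2T))\bigr).
\]
Each product is taken over those $j$ for which the limit is finite. We have
$\varpi_2(0)\ne0$, since otherwise some $\xi_j\sim2^{1-\beta}\kappa T^\beta$,
contrary to the choice of $\kappa$.

Fix a generic $x$ and put $g=P(x,\cdot)$. In the limit, (\ref{B}) gives
\begin{equation}\label{dalembert}
g(y+s)+g(y-s)=W(x)\,P(0,s)\qquad\text{for every root $y$ of $g$},
\end{equation}
where $W=(R\,\varpi_2(x)+R^{-1}\varpi_2(-x))/\varpi_2(0)$ and
$R=-\varpi_1(-x)/\varpi_1(x)$. Note that the right hand side does not depend on the
root.

Let $\omega(x)$ be the mean of the roots $y_1,\dots,y_e$ of $g$. It is an odd
rational function. If the roots coincide, we have the first alternative. Suppose
they do not. Then $e$ is even, because for odd $e$ the coefficient of $s^{e-1}$ in
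(\ref{dalembert}) is $2e\pi(x)(y-\omega)$. The coefficient of $s^e$ gives
$2\pi(x)=W(x)\pi(0)$. Hence $\pi(0)\ne0$, so $\omega$ is regular at $0$ and
$\omega(0)=0$. The coefficient of $s^{e-2}$ now shows that
\[
\binom e2(y-\omega)^2-\frac12\sum_l(y_l-\omega)^2
\]
depends neither on the root $y$ nor on $x$. Thus all $(y_l-\omega)^2$ have a
common value $\delta\ne0$, so that $P=\pi\,((y-\omega)^2-\delta)^{e/2}$, and
$e(e-2)\delta$ is a constant. For $e\ge4$ this would give $P(0)\ne0$.

Therefore $e=2$. The leading part $\pi(x)y^2$ satisfies $(H_3)$, so by
Lemma~\ref{parallel} the polynomial $\pi$ has no non-zero roots. As $\pi(0)\ne0$,
it is constant.
\end{proof}

\subsection{Equations of order higher than four}

\begin{proposition}\label{high}
Let $P(x,y)$ be non-homogeneous of degree $d\ge6$. Suppose that it defines a PDE
and satisfies $(H_3)$. Then $P$ is a reduction of (\ref{BKP}), or of
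$x^l(x^2-1)^ry^m$ with $l,m$ odd.
\end{proposition}

\begin{proof}
Since $P_d$ does not divide $P$, we can choose coordinates so that
$P_d=x^m(y^{d-m}+\cdots)$ and $x^m$ does not divide $P$. Let $\beta$ be the maximum
of $(j-d+m)/(m-i)$ over the monomials $x^iy^j$ of $P$ with $i<m$. These monomials
have $i+j<d$, so $\beta<1$. The leading part of $P$ for the weights $(\beta,1)$
contains $x^my^{d-m}$ and at least one other monomial. If $\beta<0$, it has the
form considered in Lemma~\ref{hyperbola} and has degree $d\ge6$, which is
impossible. So $0\le\beta<1$. At $y=1$ the leading part has a non-zero root
$\kappa$, which gives a branch $\xi\sim\kappa T^\beta$. Thus Lemma~\ref{branch}
applies.

Suppose first that $P=\pi(x)(y-\omega(x))^e$. After a substitution
$y\to y+\alpha x$, either $\omega=0$ or $\omega\sim\kappa'x^\gamma$ at infinity,
with $\gamma$ odd and $\gamma\ne1$. If $\omega=0$, the assertion follows from
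Lemma~\ref{parallel}. Otherwise $P$ has the leading part
$x^{\deg\pi}(y-\kappa'x^\gamma)^e$. For $\gamma<0$ its degree is $\deg\pi+e=d$,
contrary to Lemma~\ref{hyperbola}. For $\gamma\ge3$, Lemma~\ref{parabola}(a) and
the assumption $d\ge6$ give $\deg\pi=e=1$ and $\gamma=5$. So $P$ is proportional to
$x^6+\alpha x^4+x\ell$ with a linear form $\ell$. This is a reduction of
(\ref{BKP}), in which $y$ is replaced by $-\alpha x/5$.

Suppose now that $P=y^2+p(x)y+q(x)$, with $p$ odd and $q$ even. Put
$\gamma=\max(\deg p,\frac12\deg q)\ge3$. The leading part for the weights
$(1,\gamma)$ is $(y-\kappa_1x^\gamma)(y-\kappa_2x^\gamma)$ with $\kappa_1\ne0$.
If $\kappa_1=\kappa_2$, then $\gamma=\deg p$ is odd, contrary to
Lemma~\ref{parabola}(a). So Lemma~\ref{parabola}(b) applies and $\gamma=3$. Since
$d\ge6$, we have $\kappa_2\ne0$. After a rescaling,
$P=x^6-5x^3y-5y^2+\alpha x^4+x\ell$. This is a reduction of (\ref{BKP}), in which
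$y$ is replaced by $y-\alpha x/5$.
\end{proof}

\subsection{Equations of order four}

Let $P=P_4+P_2$ be a polynomial in two variables, and let $B$ be the symmetric
four-linear form with $B(k,k,k,k)=P_4(k)$. Three pairwise independent vectors of
$V$ can be written as $k_i=\lambda_iu_i$ with $u_1+u_2+u_3=0$. Put
$X_i=\lambda_i^2$. Then
\begin{equation}\label{quartic}
S_3=-18\,I\,(X_1X_2X_3)^2\sum_{\rm cyclic}
P_4(u_1)\,B(u_1,u_1,u_2-u_3,u_2-u_3)\,(X_1-X_2)(X_1-X_3),
\end{equation}
where $I$ is the invariant of $P_4$ in the basis $u_1$, $u_2-u_3$. This identity is
derived in Appendix~A.

\begin{proposition}\label{four}
If $P(x,y)=P_4+P_2$ satisfies $(H_3)$ and $P_2,P_4\ne0$, then $I=0$.
\end{proposition}

\begin{proof}
Suppose that $I\ne0$. The curve $V$ has a component $V_1$ which is not a line
through the origin, and a component $V_2$ through the origin. Every component is of
one of these two kinds, and $V$ is not a union of parallel lines because $I\ne0$.
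So we can choose $V_1$ and $V_2$ (possibly equal) that are not parallel lines. Then
$V_1+V_2$ is dense in $\CC^2$.

For generic $b\in V_1$ and $c\in V_2$ put $u_1=-b-c$, $u_2=b$, $u_3=c$. Then
$X_2=X_3=1$, while $X_1=-P_2(u_1)/P_4(u_1)\ne0,1$. Identity (\ref{quartic}) gives
$B(b+c,b+c,b-c,b-c)=0$. Letting $c\to0$, we find that $P_4=0$ on $V_1$. So $V_1$
is a line through the origin, a contradiction.
\end{proof}

\subsection{Soliton solutions to the Hietarinta equation}

\begin{proposition}\label{hietarinta}
The polynomial (\ref{Hiet}) satisfies $(H_N)$ for all $N$.
\end{proposition}

\begin{proof}
By Lemma~\ref{stable} we may assume that $P_2$ is non-degenerate and coprime to
$P_4$. Then $P_2/P_4$ is not a square, so $P$ is irreducible. Since $I=0$,
condition $(H_3)$ follows from (\ref{quartic}). Let $N\ge4$, and assume the
conditions for smaller $N$. Fix generic $k_2,\dots,k_N\in V$, and regard $S_N$ as a
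function of $a=k_1$ on the compact Riemann surface $C$ of the curve $V$. We show
that it has more zeros than poles.

The surface $C$ has two points over the node at the origin. It has four points at
infinity, where linear functions have at most simple poles. For any $k$, the
function $P(a+k)=P(a+k)-P(a)$ is a polynomial in $a$ of degree at most three, with
cubic part $\partial_kP_4(a)$. Hence $S_N$ has at most $12N$ poles.

For generic $b\in V$, the function $P(a+b)$ has exactly $12$ poles and so $12$
zeros. It has simple zeros at the two points over the origin and a double zero at
$a=-b$, and it does not vanish at $a=b$. Its remaining zeros form a divisor $Z_b$
of degree $8$. The function $P(a+b)+P(a-b)=12B(a,a,b,b)$ has at most $8$ zeros, of
which at least $4$ lie over the origin. So the common part of $Z_b$ and $Z_{-b}$
has degree at most $4$, and
\[
\deg\max(Z_b,Z_{-b})\ge12 .
\]
The curve $V$ is not invariant under any translation. Thus for fixed $k\ne0$ we
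have $P(k\pm c)\ne0$ for generic $c\in V$. Since the $k_j$ are generic, it follows
that for $b=\pm k_i$, $a\in Z_b$ and $j\ne i$ the numbers $P(a\pm k_j)$,
$P(b\pm k_j)$ and $P(a+b\pm k_j)$ are non-zero. In particular, away from the origin
the zeros attached to different $k_j$ are distinct. The function $S_N$ has zeros of
three kinds.

1) Each term of (\ref{SN}) vanishes to order at least $N-1$ at both points over the
origin.

2) Let $b=k_2$. At $a=b$ the terms with $\sigma_1=\sigma_2$ vanish, and the others
add up to a multiple of $S_{N-2}(k_3,\dots,k_N)=0$. This holds for every $b\in V$,
and $S_N$ is symmetric in $a$ and $b$. So the zero is at least double. The same is
true at all the points $a=\pm k_j$.

3) Let $b=k_2$, and work modulo $P(a+b)$ in the local ring of $C$ at a point of
$Z_b$. Put $U(c)=P(a-c)P(b-c)/P(a+b-c)$. For $j\ge3$, equation (\ref{three}) gives
\[
P(a-b)\,U(-k_j)\equiv-P(a-b)\,U(k_j).
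\]
The terms of $S_N$ with $\sigma_1\ne\sigma_2$ are divisible by $P(a+b)$. Applying
the congruence to the other terms, we get
\[
S_N\equiv P(a-b)\prod_{j\ge3}U(k_j)\cdot S_{N-1}(a+b,k_3,\dots,k_N).
\]
The polynomial $S_{N-1}(k,k_3,\dots,k_N)$ in $k$ vanishes on $V$, so it is
divisible by $P(k)$. Hence $S_N\equiv0$. By symmetry, $S_N$ vanishes on each
divisor $Z_{\pm k_j}$, with multiplicities.

Altogether there are at least $(2+4+12)(N-1)$ zeros. For $N\ge4$ this exceeds
$12N$, so $S_N=0$.
\end{proof}

\begin{remark}
The cases $N=3,4$ are due to Hietarinta \cite{Hi87,Hi97}. Induction by counting
zeros goes back to Hirota's proof for the KdV equation \cite{H71}, where the
dispersion curve is rational. Here the curve has genus two.
\end{remark}

\section{Equations in any number of variables}

\subsection{Quartic polynomials}

\begin{proposition}\label{quarticn}
A non-homogeneous polynomial of degree four on $\CC^n$, $n\geq2$, that satisfies
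$(H_3)$ is a reduction of (\ref{KP}), (\ref{HSI}) or (\ref{Hiet}).
\end{proposition}

\begin{proof}
Substitution into (\ref{three}) shows that the following four polynomials do not
satisfy $(H_3)$:
\[
\begin{array}{c|l|ccc|r}
&\text{polynomial}&a&b&c&S_3/2\\ \hline
{\rm(i)}&x^4-y^2-z^2&(1,1,0)&(1,-1,0)&(1,0,1)&2304\\
{\rm(ii)}&x^3y-z^2&(1,1,1)&(1,1,-1)&(1,0,0)&288\\
{\rm(iii)}&y(z-xy^2)&(1,1,1)&(0,1,0)&(1,2,4)&2592\\
{\rm(iv)}&y(z-x^3-y^3)&(1,1,2)&(1,2,9)&(1,0,0)&-19440
\end{array}
\]

By Proposition~\ref{cone}, $P_4$ is a product of four linear forms. By
Proposition~\ref{four} and continuity, $I=0$ on every plane. So no restriction of
$P_4$ to a plane has a root of multiplicity exactly two. This excludes the case of
exactly three distinct factors. Suppose that there are four distinct factors, and
that they span a space of dimension at least three. Then the span of some two of
them contains neither of the others. A generic plane through a generic common zero
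of these two gives an exactly double root. We conclude that $P_4$ depends on at
most two coordinates $x,y$, and that it has $I=0$.

Let $P_4=x^4$. If the rank of $P_2|_{x=0}$ is at least two, we restrict $P$ to a
suitable three-dimensional subspace and take the leading part for the weights
$(1,2,2)$. This gives (i). So the rank is at most one, and $P_2=3Y^2-4xZ$ for some
linear forms $Y,Z$. Thus $P$ is a reduction of (\ref{KP}).

Now suppose that $P_4$ is not a fourth power, and put $K=\{x=y=0\}$. Given
$0\ne\nu\in K$, restrict $P$ to the span of $\nu$ and a complement of $K$, and let
$z$ be the coordinate along $\nu$. By (\ref{normal}) we can take
$P_4=x^3y+\kappa y^4$. If $P_2(\nu)\ne0$, the leading part for the weights
$(3,1,5)$ is (ii) up to rescaling. So $P_2|_K=0$, and $\partial_\nu P_2$ is a
linear form in $x,y$.

If this form is zero for all $\nu\in K$, then $P$ depends only on $x,y$. By
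(\ref{normal}) it is then a reduction of (\ref{HSI}) or (\ref{Hiet}).

Otherwise take $\nu$ with $\partial_\nu P_2\ne0$, and choose new coordinates $x,y$
so that $\partial_\nu P_2=y$. The leading part for the weights $(1,1,3)$ is
$P_4+yz$. If $y$ does not divide $P_4$, a further leading part, for the weights
$(1,0,4)$, is equivalent to (i). So $y$ divides $P_4$. Among the forms
(\ref{normal}), examples (iii) and (iv) leave only $P_4=x^3y$. Hence for every
$\nu\in K$ the form $\partial_\nu P_2$ is a multiple of the simple factor $y$ of
$P_4$. This means that $P_2=\alpha x^2-yZ$ with a linear form $Z$, and $P$ is a
reduction of (\ref{HSI}).
\end{proof}

\subsection{The classification}

In addition to (\ref{KP})--(\ref{Hiet}), we need the following even polynomials:
\begin{equation}\label{linear}
x^ly^m;\qquad\quad x^ly^mz^{2r},\quad x^l(x^2-1)^ry^m\qquad
(l,m\text{ odd in the last two}).
\end{equation}
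These families also occur in \cite{Hi87}; for the monomials see \cite{GP}.

\begin{proposition}\label{sufficient}
Quadratic forms and the polynomials (\ref{KP})--(\ref{Hiet}), (\ref{linear})
satisfy $(H_N)$ for all $N$.
\end{proposition}

\begin{proof}
It is classical \cite{DJKM,JM,H04} that (\ref{tau}) solves (\ref{hirota}) for every
$N$ and for generic wave vectors $(x,y,z)$ of the form
\[
\begin{array}{ll}
(p-q,\ p^2-q^2,\ p^3-q^3)&\text{in the case (\ref{KP})},\\
(p+q,\ p^{-1}+q^{-1},\ p^3+q^3)&\text{in the case (\ref{HSI}) with }\alpha=-3,\\
(p+q,\ p^3+q^3,\ p^5+q^5)&\text{in the case (\ref{BKP})}.
\end{array}
\]
Such vectors are dense in the irreducible surface $V$, so $(H_N)$ holds. Other
values of $\alpha$ are obtained by rescaling $y$ and by a limit. The case
(\ref{Hiet}) is Proposition~\ref{hietarinta}.

Every quadratic form is a reduction of a non-degenerate form in at least three
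variables. For the latter $A(k_i,k_j)=1$, so
$\tau=\prod_i(1+\ep_ie^{(k_i,{\bf t})})$. This function solves (\ref{hirota}),
which reads $P(\partial)\log\tau=0$.

For the monomials in (\ref{linear}), the case of three vectors on three different
hyperplanes is covered by Lemma~\ref{forms}. In all other cases with $N\ge3$, two
of the vectors lie on one hyperplane.

Finally, let $P=x^l(x^2-1)^ry^m$. The sum $S_N$ vanishes if two of the vectors have
$y=0$. It vanishes termwise if three of them have $x\in\{0,\pm1\}$, since for any
choice of signs two of these coordinates differ by at most one. This leaves $N=3$
and identity (\ref{Gamma}) with $u,v\in\{0,\pm1\}$, in which both sides are zero.
\end{proof}

\begin{theorem}\label{classification}
Let $P$ be an even polynomial with $P(0)=0$, of any degree and in any number of
variables, that defines a PDE. Then $P$ satisfies the three-soliton condition if
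and only if it is a reduction of one of the following:
\begin{itemize}
\item[1)] the KP, Hirota--Satsuma--Ito, BKP and Hietarinta polynomials
(\ref{KP})--(\ref{Hiet});
\item[2)] a quadratic form or one of the polynomials (\ref{linear});
\item[3)] the product $xyzw$ of four variables.
\end{itemize}
\end{theorem}

\begin{proof}
Sufficiency follows from Proposition~\ref{sufficient} and
Lemmas~\ref{stable} and \ref{forms}. Let $P$ satisfy $(H_3)$. If $P$ is
homogeneous, we apply Proposition~\ref{cone} and Lemma~\ref{forms}. If it is
non-homogeneous and $d=4$, we apply Proposition~\ref{quarticn}.

In the remaining case Proposition~\ref{high} applies on a generic plane. For given
$d$ it leaves finitely many types, so one of them occurs for a Zariski dense set of
planes.

If this type is (\ref{BKP}), then $P_6$ is a sixth power on these planes. Hence
$P_6=x^6$ for a linear form $x$ on $\CC^n$. In the same way $x^3$ divides $P_4$,
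say $P_4=-5x^3Y$, and $x$ divides $P_2+5Y^2$. So $P$ is a reduction of (\ref{BKP}).

If the type is $x^l(x^2-1)^ry^m$, put $\mu=l+m$. On these planes
$-P_{\mu+2}/(rP_\mu)$ is the square of a linear form. Hence it equals $x^2$ for a
linear form $x$ on $\CC^n$. In the same way $P=(1-x^2)^rP_\mu$, and $P_\mu/x^l$ is
the $m$th power of a linear form.
\end{proof}

\subsection{From three solitons to $N$ solitons}

\begin{theorem}\label{main}
Let $P$ define a PDE and satisfy the three-soliton condition. Then $P$ satisfies
the $N$-soliton condition for all $N$, unless it is a product of four pairwise
non-proportional linear forms and is not a reduction of $x^4-xy^3$. Every such
product satisfies $(H_3)$ and violates $(H_4)$.
\end{theorem}

\begin{proof}
A product of four linear forms, two of which are proportional, is a reduction of
$xyz^2$. In view of Theorem~\ref{classification} and Proposition~\ref{sufficient},
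it remains to consider $P=\ell_1\ell_2\ell_3\ell_4$ with pairwise non-proportional
factors. We must show that if $(H_4)$ holds, then $P$ is a reduction of
$x^4-xy^3$.

Take generic $k_i\in\ker\ell_i$ and put $x_{li}=\ell_l(k_i)$. Let $\Theta_l$ be the
determinant (\ref{alternant}) in the three variables $s_ix_{li}$, $i\ne l$. By
(\ref{SN}),
\[
S_4(s_1k_1,\dots,s_4k_4)=\pm\prod_{l\ne i}s_ix_{li}\cdot
\sum_\sigma(\Theta_1\Theta_2\Theta_3\Theta_4)(\sigma_1s_1,\dots,\sigma_4s_4).
\]
So $(H_4)$ requires the coefficient of $s_1^6s_2^6s_3^2s_4^2$ in
$\Theta_1\Theta_2\Theta_3\Theta_4$ to vanish. Each $\Theta_l$ contributes one cube
and one first power. The cubes must be those of $s_1$ and $s_2$, and the first
powers those of $s_3$ and $s_4$. The coefficient is therefore
\[
\pm(x_{12}x_{21})^3\,x_{34}x_{43}\,
\bigl(x_{31}^3x_{42}^3+x_{32}^3x_{41}^3\bigr)
\bigl(x_{13}x_{24}+x_{14}x_{23}\bigr).
\]
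One of the last two factors must vanish identically. If the first does, then
$\ell_3/\ell_4$ is constant on $\ker\ell_1$ and on $\ker\ell_2$. If the second
does, then $\ell_1/\ell_2$ is constant on $\ker\ell_3$ and on $\ker\ell_4$. In both
cases the four forms span a two-dimensional space, and their cross-ratio satisfies
$\lambda^3=-1$. Renumbering the forms, we also get $(1-\lambda)^3=-1$. Hence
$\lambda^2-\lambda+1=0$, and $P$ is an equianharmonic binary quartic.
\end{proof}

\begin{corollary}
For every partial differential equation (\ref{hirota}), the three- and four-soliton
conditions together imply all the soliton conditions. If $P$ has a non-linear
irreducible factor and $d>2$, the three-soliton condition alone implies all of
them, and it forces $P$ to have degree $4$ or $6$ and to depend on at most three
linear forms.
\end{corollary}

\begin{proof}
The first statement follows from Theorem~\ref{main}. Under the further hypotheses
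only item 1) of Theorem~\ref{classification} can occur.
\end{proof}

\begin{remark}
It was observed in \cite{GP} that $xyzw$ has three-soliton solutions but no genuine
four-soliton solutions.
\end{remark}

\begin{remark}
For irreducible $P$, Theorem~\ref{main} also proves the componentwise conjecture
of \cite{S1,S2}. For reducible $P$ that conjecture assumes the three-soliton
condition on only one component of $V$, and it is not settled here.
\end{remark}

\section*{Appendix A: Proof of identity (\ref{quartic})}
\addcontentsline{toc}{section}{Appendix A: Proof of identity (\ref{quartic})}

Below $\{i,j,l\}=\{1,2,3\}$, and all sums are over $i$. For $k_1,k_2,k_3\in V$ put
\[
e_i=6B(k_j,k_j,k_l,k_l),\qquad o_i=P(k_j+k_l)-e_i,\qquad
g_i=12B(k_i,k_i,k_j,k_l).
\]
Then $P(k_j\pm k_l)=e_i\pm o_i$ and
$P(\sum\sigma_ik_i)=\sum\bigl(e_i+\sigma_j\sigma_l(o_i+g_i)\bigr)$. Summation over
the signs gives
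\[
\tfrac18S_3=e_1e_2e_3\sum e_i+
\sum\bigl(g_ie_io_jo_l-(o_i+g_i)o_ie_je_l\bigr).
\]

Fix $P_4$ and the vectors $u_i$, and treat the $\lambda_i$ as free variables. The
form $P_2$ is then determined by the conditions $P_2(u_i)=-X_iP_4(u_i)$. We have
\[
e_i=X_jX_lE_i,\qquad g_i=X_i\lambda_j\lambda_lG_i,\qquad
o_i=\lambda_j\lambda_lO_i,
\]
where $E_i=6B(u_j,u_j,u_l,u_l)$, $G_i=12B(u_i,u_i,u_j,u_l)$ and
\[
O_i=X_j\bigl(4B(u_j,u_j,u_j,u_l)+P_4(u_j)\bigr)
+X_l\bigl(4B(u_l,u_l,u_l,u_j)+P_4(u_l)\bigr)-X_iP_4(u_i).
\]
Thus $S_3=8(X_1X_2X_3)^2\,\Sigma$, where
\[
\Sigma=E_1E_2E_3\sum E_iX_jX_l+
\sum\bigl(G_iE_iO_jO_l-(O_i+X_iG_i)O_iE_jE_l\bigr)
\]
is a quadratic form in $X_1,X_2,X_3$.

At $\lambda=(1,1,1)$ we have $k_1+k_2+k_3=0$. There all $P(k_j+k_l)$ vanish, and
$P(k_1+k_2+k_3)$ vanishes to second order. So every term of (\ref{three}) vanishes
to second order, and $(1,1,1)$ lies in the kernel of $\Sigma$. It follows that
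\[
\Sigma=\sum c_i(X_i-X_j)(X_i-X_l),
\]
where $c_i$ is the coefficient of $X_i^2$ in $\Sigma$.

To find $c_1$, write $P_4(xu_1+y(u_2-u_3))=\sum_m\binom4m b_mx^{4-m}y^m$. Then
\begin{gather*}
E_1=\tfrac38(b_0-2b_2+b_4),\qquad E_{2,3}=\tfrac32(b_0\pm2b_1+b_2),\\
G_1=3(b_0-b_2),\qquad G_{2,3}=-\tfrac32\bigl(b_0-b_2\mp(b_1-b_3)\bigr).
\end{gather*}
The coefficients of $X_1$ in $O_1,O_2,O_3$ are $-b_0$, $-b_0-2b_1$, $-b_0+2b_1$.
We collect the terms containing $E_1$, the terms containing $E_2E_3$, and the
remaining two terms:
\begin{align*}
c_1={}&-6b_0^2b_2E_1+b_0(2b_0-3b_2)E_2E_3\\
&-\tfrac92b_0\bigl((b_0-b_2)(b_0^2+b_0b_2-4b_1^2)+2b_1b_2(b_1-b_3)\bigr)\\
={}&-\tfrac94\,b_0b_2\,(b_0b_4-4b_1b_3+3b_2^2).
\end{align*}
The bases obtained from $u_1$, $u_2-u_3$ by cyclic permutations have the same
determinant, so they give the same value of $I$. This proves (\ref{quartic}).

\begin{thebibliography}{99}

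\bibitem{DJKM} E. Date, M. Jimbo, M. Kashiwara and T. Miwa,
{\it Transformation groups for soliton equations IV. A new hierarchy of soliton
equations of KP-type}, Physica D {\bf 4} (1982) 343--365.

\bibitem{GP} M. G\"urses and A. Pekcan,
{\it Higher order Hirota bilinear forms}, arXiv:2511.18466.

\bibitem{Hi87} J. Hietarinta,
{\it A search for bilinear equations passing Hirota's three-soliton condition. I.
KdV-type bilinear equations}, J. Math. Phys. {\bf 28} (1987) 1732--1742.

\bibitem{Hi97} J. Hietarinta,
{\it Introduction to the Hirota bilinear method}, arXiv:solv-int/9708006.

\bibitem{H71} R. Hirota,
{\it Exact solution of the Korteweg--de Vries equation for multiple collisions of
solitons}, Phys. Rev. Lett. {\bf 27} (1971) 1192--1194.

\bibitem{H80} R. Hirota,
{\it Direct methods in soliton theory}, in: Solitons (R.K. Bullough and
P.J. Caudrey, eds.), Springer, 1980, 157--176.

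\bibitem{H04} R. Hirota,
{\it The Direct Method in Soliton Theory}, Cambridge University Press, 2004,
Chapter 3.

\bibitem{HI} R. Hirota and M. Ito,
{\it Resonance of solitons in one dimension}, J. Phys. Soc. Japan {\bf 52} (1983)
744--748.

\bibitem{JM} M. Jimbo and T. Miwa,
{\it Solitons and infinite dimensional Lie algebras}, Publ. RIMS {\bf 19} (1983)
943--1001.

\bibitem{NZ} S.M. Natanzon and A.V. Zabrodin,
{\it Formal solution to the KP hierarchy}, preprint ITEP-TH-16/15, arXiv,
September 2015.

\bibitem{S1} Shi Zhenhua,
{\it Multiplicity and parity in Hirota's $N$-soliton conditions: the bilinear
families $L\,(D_x^3+\Lambda)^{2n+1}$}, arXiv:2611.04953.

\bibitem{S2} Shi Zhenhua,
{\it Towards the componentwise three-soliton conjecture: cones, collisions, soft
momenta and graphs}, arXiv:2611.22194.

\bibitem{ZS} V.E. Zakharov and E.I. Schulman,
{\it Degenerative dispersion laws, motion invariants and kinetic equations},
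Physica D {\bf 1} (1980) 192--202.

\bibitem{Zh} D.-j. Zhang,
{\it Integrability and transformations in the bilinear method: An introduction},
arXiv:2606.16205.

\end{thebibliography}

\end{document}
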